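\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,tikz}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}

\title[Ill-posedness among piecewise constant solutions]{Ill-posedness of the two-dimensional Riemann problem among piecewise constant self-similar flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Riemann problem for the isentropic Euler system in the plane can have several admissible solutions which are self-similar, stay away from the vacuum and consist of finitely many constant states. For a suitable genuinely nonlinear pressure, a four-quadrant problem has infinitely many such solutions. They are irrotational, all their discontinuities are uniformly stable Lax shocks, and they all continue the same Lipschitz compression wave. Nonuniqueness among piecewise constant solutions holds for an open and dense set of genuinely nonlinear pressure laws, and also for some strictly convex ones. The proofs do not use convex integration.
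\end{abstract}

\maketitle

\section{Introduction}

The density $\rho$ and the velocity $v$ of an isentropic gas in the plane solve the Cauchy problem
\begin{equation}\label{e:euler}
\left\{\begin{array}{l}
\partial_t\rho+\div_x(\rho v)=0\\
\partial_t(\rho v)+\div_x(\rho v\otimes v)+\nabla_x[p(\rho)]=0\\
(\rho,v)(\cdot,0)=(\rho^0,v^0).
\end{array}\right.
\end{equation}
We denote by $\PP$ the set of smooth positive pressure laws on $]0,\infty[$ such that
\begin{equation}\label{e:gnl}
p'>0\qquad\text{and}\qquad 2p'+\rho p''>0,
\end{equation}
with the topology of $C^\infty_{loc}$. These two conditions, hyperbolicity and genuine nonlinearity, are the standard hypotheses of the one-dimensional theory \cite{da}. A weak solution is called admissible if
\begin{equation}\label{e:energy}
\partial_t\Big(\rho I(\rho)+\rho\frac{|v|^2}{2}\Big)+\div_x\Big[\Big(\rho I(\rho)+\rho\frac{|v|^2}{2}+p(\rho)\Big)v\Big]\le 0,
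\end{equation}
where the internal energy $I$ is defined by $\rho^2I'(\rho)=p(\rho)$.

Chiodaroli, De Lellis and Kreml \cite{cdk} found Riemann data, and even Lipschitz data, with infinitely many bounded admissible solutions. Their solutions oscillate on all scales, and they asked how irregular solutions must be for uniqueness to fail. They also showed that their Riemann data have only one admissible $BV$ solution which is a function of $x_2/t$. One might therefore hope that uniqueness survives among the self-similar wave patterns of classical gas dynamics. We prove that it fails already for the simplest of them.

By \emph{Riemann data} we mean data which are constant, with positive density, on each of finitely many sectors centered at the origin. A solution is \emph{polygonal} if it is a function of $x/t$ which is constant, with positive density, on each of finitely many polygons (see Definition \ref{d:poly}). Our main result is the following.

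\begin{theorem}\label{t:main}
There is $p\in\PP$ for which the four-quadrant data
\begin{equation}\label{e:data}
\rho^0=1,\qquad v^0(x)=-18\,(\sgn x_1,\sgn x_2)
\end{equation}
have infinitely many admissible polygonal solutions. These solutions are irrotational, and all their discontinuities are Lax shocks which are uniformly stable in the sense of Majda. Moreover, \eqref{e:data} is the limit as $t\uparrow0$ of a bounded, locally Lipschitz solution on $\R^2\times]-\infty,0[$ with $\inf\rho>0$.
\end{theorem}

\begin{corol}\label{c:lip}
For the same $p$ there are Lipschitz initial data with infinitely many bounded admissible solutions on $\R^2\times[0,\infty[$, each with $\inf\rho>0$. They are locally Lipschitz and coincide for $t<1$. For $t>1$ each consists of finitely many constant states separated by planar, uniformly stable shocks.
\end{corol}

Every front in these solutions is the classical solution of a one-dimensional Riemann problem. So uniqueness is restored neither by $BV$ regularity, nor by self-similarity, nor by any condition on individual fronts which accepts stable shocks.

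The pressure of Theorem \ref{t:main} is built together with the solutions. If two solutions are enough, no tuning is needed.

\begin{theorem}\label{t:generic}
There is an open and dense set $\mathcal O\subset\PP$ such that, for every $p\in\mathcal O$, some Riemann data have two admissible polygonal solutions. The set $\mathcal O$ contains $\rho^\gamma$ for $0<\gamma<\frac12$, and $\rho^\Gamma+c\rho^\gamma$ for every such $\gamma$, every $\Gamma>\gamma$ and every $c>0$.
\end{theorem}

Both theorems rely on a range of densities where the sound speed decreases. In particular, we prove that $\mathcal O$ is dense by softening a given law at high densities. A different mechanism shows that convexity of $p$ does not restore uniqueness.

\begin{theorem}\label{t:convex}
There are $p\in\PP$ with $p''>0$ and Riemann data with two admissible polygonal solutions. The first contains only shocks, the second contains shocks and vortex sheets. All the shocks are uniformly stable Lax shocks.
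\end{theorem}

Our methods do not cover the polytropic laws $\rho^\gamma$ with $\gamma\ge1$. We do not know whether polygonal solutions are unique in that case.

\subsection{Convex integration and shock reflection}
Nonuniqueness of bounded admissible solutions goes back to De Lellis and Sz\'ekelyhidi \cite{dls}. After \cite{cdk} it was proved for planar Riemann problems containing a shock \cite{ck,km}, for some smooth data \cite{ckms}, for some vortex sheets \cite{ks,ho} and for a dense set of data \cite{bm}. Giri and Kwon \cite{gk} reached H\"older exponents below $\frac17$, and Krupa \cite{kr} treated one space dimension for a pressure which is not genuinely nonlinear. All these results use convex integration. We borrow from \cite[Section 7]{cdk} and \cite{ks} the idea of treating the pressure as an unknown. Outside gas dynamics, Sever \cite{sev} found a one-dimensional system of five equations with nonunique self-similar entropy solutions.

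The closest precedent for our results is numerical. Elling \cite{el} computed what appears to be a second solution of a two-dimensional Riemann problem for the full Euler system. His device of replacing a solid wedge by stagnant gas is used in Section \ref{s:second}.

The local alternatives which we exploit are classical: weak or strong reflection, and regular or Mach reflection (see \cite{bd,se}). The difficulty is to complete both choices to solutions in the whole plane with the same data. For potential flow, global reflection patterns have been constructed \cite{cf,ell} and proved unique in a natural class \cite{cfx}, while strong reflections have been excluded in certain cases \cite{el2}. For the four-quadrant problem we refer to \cite{zz}. The radial analogue of \eqref{e:data} is Noh's problem, studied for general equations of state in \cite{vg}. We know of no earlier Riemann data for \eqref{e:euler}--\eqref{e:gnl} with two piecewise constant admissible solutions.

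\section{Ideas of the proof and plan of the paper}

\subsection{Polygonal solutions}
Our solutions have the symmetries of a regular polygon. It is therefore enough to build them in a sector of the plane $\xi=x/t$, whose sides act as walls. Near the origin a self-similar flow is subsonic, which normally leads to a free boundary problem. We avoid it by arranging that the last shock is perpendicular to a wall and leaves the gas at rest. Only algebraic conditions remain. They are listed in Section \ref{s:poly}.

\subsection{Stopping or reflecting}
Suppose that gas flows toward the origin along one wall and meets the other wall at a point $P$. A shock issuing from $P$ can stop the gas. It can also turn the gas along the second wall, and then the same choice appears closer to the origin. Both options are computed in Section \ref{s:algebra}, and each prescribes one point on the graph of $p$. In Section \ref{s:first} we find an infinite sequence of reflections for which all these points lie on a single law in $\PP$. The sequence can then be stopped at any step. In Section \ref{s:second} the pressure is given, and a topological argument produces data for which one can stop at either of the first two steps.

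\subsection{Convex pressures}
For convex $p$ this mechanism is impossible (Remark \ref{r:convex}). In Section \ref{s:third} we let one incident shock undergo either a regular or a Mach reflection. In a thin sector the subsequent shocks are weak, and the algebraic system has an explicit limit. We solve the limit system in rational numbers and conclude with the implicit function theorem.

\section{Polygonal solutions}\label{s:poly}

\subsection{Admissible solutions and their fronts}
An \emph{admissible solution} is a bounded pair $(\rho,v)\in C([0,\infty[;L^1_{loc}(\R^2))$ with $\inf\rho>0$ which takes the initial data and satisfies \eqref{e:euler} and \eqref{e:energy} in distributions for $t>0$. By the continuity at $t=0$, it is also admissible in the sense of \cite{cdk}.

We write $\tau=1/\rho$. Condition \eqref{e:gnl} says that $p$, as a function of $-\tau$, has positive first and second derivatives. The first derivative is $\rho^2p'(\rho)$.

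\begin{definition}\label{d:poly}
A pair $(\rho,v)$ is \emph{polygonal} if it depends only on $\xi=x/t$ and is constant, with $\rho>0$, on each of finitely many open polygons, possibly unbounded, whose closures cover the $\xi$-plane.
\end{definition}

As $t\downarrow0$, a polygonal pair converges in $L^1_{loc}$ to Riemann data. Two pairs which agree for large $|\xi|$ have the same data.

\begin{definition}\label{d:fronts}
Consider an edge between two states $(\rho_\pm,v_\pm)$ with pressures $p_\pm$. Let $\nu$ be a normal of any length pointing to the side $-$, and set $W_\pm=(\xi-v_\pm)\cdot\nu$ for $\xi$ on the edge. The edge is a \emph{shock from $-$ to $+$} if, for some $\kappa>0$,
\begin{equation}\label{e:RH}
v_+-v_-=\kappa\nu,\qquad \rho_-W_-=\rho_+W_+>0,\qquad p_+-p_-=\kappa\rho_-W_-.
\end{equation}
It is a \emph{vortex sheet} if $\rho_+=\rho_-$ and $W_+=W_-=0$.
\end{definition}

For $|\nu|=1$ we have $W_--W_+=\kappa$. Hence \eqref{e:RH} implies $\rho_+>\rho_-$ and, for $\xi$ on the shock,
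\begin{equation}\label{e:bern}
|\xi-v_-|^2-|\xi-v_+|^2=(p_+-p_-)(\tau_-+\tau_+).
\end{equation}

\begin{proposition}\label{p:red}
Let $p\in\PP$ and let $\Sigma$ be a sector with vertex $0$ and opening $\pi/n$, $n\in\mathbb N$. Consider a polygonal pair on $\Sigma$ such that
\begin{itemize}
\item[(i)] every interior edge is a shock or a vortex sheet, with $p_\pm=p(\rho_\pm)$;
\item[(ii)] if a polygon has an edge on a side of $\Sigma$, its velocity is parallel to that side.
\end{itemize}
Then its extension by reflections is an admissible solution, and its shocks satisfy the Lax inequalities.
\end{proposition}

\begin{proof}
By (ii) the reflections create no new discontinuity. The extension is constant on finitely many polyhedral cones of space-time, so it suffices to check the jump conditions on their faces. Take $|\nu|=1$. The Rankine--Hugoniot conditions are $[\rho W]=0$ and $[\rho Wv]=[p]\nu$, and they hold in both cases. The relative energy flux through a vortex sheet vanishes.

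At a shock the mass flux $j=\rho_\pm W_\pm$ satisfies $j^2=(p_+-p_-)/(\tau_--\tau_+)$. Convexity in $\tau$ gives $\rho_-^2p'(\rho_-)<j^2<\rho_+^2p'(\rho_+)$, that is, the Lax inequalities $W_-^2>p'(\rho_-)$ and $W_+^2<p'(\rho_+)$. In the frame moving with velocity $\xi$, the energy flux from $-$ to $+$ is $j(I+p\tau+\frac12|v-\xi|^2)$. By \eqref{e:bern} its jump is
\[
j\left(\int_{\tau_+}^{\tau_-}p(1/\tau)\,d\tau-\frac{p_++p_-}{2}(\tau_--\tau_+)\right),
\]
which is negative by convexity. This proves \eqref{e:energy}.
\end{proof}

We use Majda's criterion \cite{ma} (see also \cite{bs}): a Lax shock of \eqref{e:euler} is uniformly stable if $\mathcal M^2(\rho_+/\rho_--1)<1$, where $\mathcal M^2=W_+^2/(|\nu|^2p'(\rho_+))$. By \eqref{e:RH} this is the inequality
\begin{equation}\label{e:majda}
p_+-p_-<\rho_+p'(\rho_+),
\end{equation}
which always holds if $p$ is convex in $\rho$.

\subsection{Interpolation of the pressure}
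\begin{lemma}\label{l:interp}
Let $z_0<z_1<\dots$ be a finite or infinite sequence. Suppose that the numbers $y_i,d_i$ satisfy
\[
d_i<k_i:=\frac{y_{i+1}-y_i}{z_{i+1}-z_i}<d_{i+1}.
\]
Then there is a smooth $h$ on $\bigcup_i[z_i,z_{i+1}]$ with $h''>0$, $h(z_i)=y_i$ and $h'(z_i)=d_i$. At each $z_i$ one may prescribe any germ compatible with these conditions.
\end{lemma}

\begin{proof}
Fix the germs. On $[z_i,z_{i+1}]$ we need a smooth positive function $h''$, given near the endpoints, such that
\[
\int h''=d_{i+1}-d_i,\qquad\int(z_{i+1}-z)h''(z)\,dz=(k_i-d_i)(z_{i+1}-z_i).
\]
These conditions prescribe a positive mass and a barycenter in the open interval. Take a positive function of very small mass with the right germs, and add a nonnegative bump which corrects the mass and the barycenter.
\end{proof}

\section{The algebraic identities for one reflection}\label{s:algebra}

In this and the next two sections $\Sigma=\{0<\xi_2<\xi_1\}$. Let $e,e'$ be the unit vectors of its sides, in either order. We use orthonormal coordinates in which $e=(1,0)$ and $e'=(1,1)/\sqrt2$. For positive $\rho,s,N$, the \emph{inflow $(\rho,s,N)$ along $e$} is the state $(\rho,-2Nse)$ together with the point $P=(s,s)=\sqrt2se'$.

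\begin{lemma}\label{l:step}
Consider the inflow $(\rho,s,N)$ along $e$.
\begin{itemize}
\item[(a)] \emph{Stopping.} The segment from $P$ to $(s,0)$ is a shock from this state to $((2N+1)\rho,0)$, provided the pressure jump is $2\rho s^2N(2N+1)$.
\item[(b)] \emph{Reflecting.} For $0<\lambda<1$ set
\begin{equation}\label{e:step}
r=\frac{N+N\lambda+\lambda}{\lambda(1+N-N\lambda)},\qquad s'=\frac{\sqrt2\,\lambda s}{1+\lambda},\qquad N'=\frac{N(1-\lambda^2)}{2\lambda}.
\end{equation}
The segment from $P$ to $P'=\sqrt2s'e$ is a shock from this state to the state of the inflow $(r\rho,s',N')$ along $e'$, provided the pressure jump is $2\rho s^2N(N+N\lambda+\lambda)$.
\end{itemize}
In both cases the new state lies on the side of the origin.
\end{lemma}

\begin{proof}
We check \eqref{e:RH}. In (a) take $\nu=(1,0)$ and $\kappa=2Ns$. Then $W_-=(2N+1)s$ and $W_+=s$. In (b) take $\nu=(1+\lambda,\lambda-1)$, which is orthogonal to $P-P'$, and $\kappa=Ns$. Then $v_+=-Ns(1-\lambda)(1,1)=-2N's'e'$, and
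\[
W_-=2s(N+N\lambda+\lambda),\qquad W_+=2s\lambda(1+N-N\lambda).\qedhere
\]
\end{proof}

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=1.2,font=\small]
\draw (4,0)--(0,0)--(2.9,2.9);
\draw[very thick] (4,2)--(2,2)--(2,0);
\node at (3.3,2.4) {$0$};\node at (3,1) {$1$};\node at (1.4,.6) {$1^*$};
\node[above left] at (2,2) {$P_1$};
\begin{scope}[xshift=5.5cm]
\draw (4,0)--(0,0)--(2.9,2.9);
\draw[very thick] (4,2)--(2,2)--(1.4,0)--(.7,.7);
\node at (3.3,2.4) {$0$};\node at (3,1) {$1$};\node at (1.3,.8) {$2$};\node at (.72,.27) {$2^*$};
\node[above left] at (2,2) {$P_1$};\node[below] at (1.4,0) {$P_2$};
\end{scope}
\end{tikzpicture}
\caption{The first two solutions of Theorem \ref{t:main} in $\Sigma$ (not to scale). Starred states are at rest.}\label{f:train}
\end{figure}

\begin{remark}\label{r:convex}
If $p$ is convex, one cannot stop both before and after a reflection. The chord of $p$ associated with (a) has slope $s(s+2Ns)$. This slope decreases under (b), since $s'<s$ and $N's'<Ns$. But both endpoints of the chord move to the right, since $r>1$ and $r(2N'+1)>(N+N\lambda+\lambda)/\lambda>2N+1$.
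\end{remark}

\section{First method: infinitely many solutions from a compression wave}\label{s:first}

\subsection{The sequence of states}
State $0$ has density $\rho_0=1$, pressure $p_0=1$ and velocity $(-18,-18)$. It occupies $\Sigma\cap\{\xi_2>1\}$. State $1$ is the inflow $(\rho_1,s_1,N_1)=(19,1,9)$ along the $\xi_1$-axis, with $p_1=343$. The half-line $\{\xi_2=1,\ \xi_1>1\}$ is a shock from $0$ to $1$: take $\nu=(0,1)$ and $\kappa=18$, so that $W_-=19$ and $W_+=1$.

For $j\ge1$, state $j+1$ is obtained from state $j$ by reflecting with $\lambda=1/N_j$, and state $j^*$ is obtained from state $j$ by stopping. The pressures are defined by the jumps in Lemma \ref{l:step}. Writing $N=N_j$ and $B=B_j=N^2+N+1$, we have
\begin{align*}
N_{j+1}&=\tfrac12(N^2-1),& s_{j+1}&=\sqrt2\,s_j/(N+1),\\
\rho_{j+1}&=\rho_jB/N,& p_{j+1}&=p_j+2\rho_js_j^2B,\\
\rho_{j^*}&=\rho_j(2N+1),& p_{j^*}&=p_j+2\rho_js_j^2N(2N+1).
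\end{align*}
In particular $N_j\ge9$ for all $j$, and $\rho_j\to\infty$.

\begin{lemma}\label{l:pressure}
There is $p\in\PP$ with $p(\rho)=\rho$ for $\rho\le1$ whose graph contains all the points $(\rho_j,p_j)$ and $(\rho_{j^*},p_{j^*})$, and for which all the shocks $j\to j+1$ and $j\to j^*$ satisfy \eqref{e:majda}.
\end{lemma}

\begin{proof}
We have $1<\rho_{j^*}/\rho_{j+1}=N(2N+1)/B<2$ and $\rho_{j+2}/\rho_{j+1}>10$. So the states, ordered by density, are
\[
0,\ 1,\ 2,\ 1^*,\ 3,\ 2^*,\ 4,\ 3^*,\ \dots
\]
For two states set $k(i,l)=(p_l-p_i)/(\tau_i-\tau_l)$, and let $\omega_j=2\rho_j^2s_j^2$. For $j\ge1$ we compute
\[
k(j,j+1)=\frac{\omega_jB^2}{N^2+1},\qquad k(j+1,j^*)=\omega_jB(2N+1),\qquad \frac{\omega_{j+1}}{\omega_j}=\frac{2B^2}{N^2(N+1)^2}>2.
\]
We claim that
\begin{equation}\label{e:chain}
\rho_{j+1}(p_{j+1}-p_j)<k(j+1,j^*)<\rho_{j^*}(p_{j^*}-p_j)<k(j^*,j+2)<k(j+2,(j+1)^*).
\end{equation}
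The first and third terms are $\omega_jB^2/N$ and $\omega_jN(2N+1)^2$. Hence the first two inequalities both reduce to $B<N(2N+1)$. Next, using $B_{j+1}^2>(N_{j+1}^2+1)(N_{j+1}+1)^2$ and $N\ge9$,
\[
k(j+1,j+2)>2\omega_j(N_{j+1}+1)^2=\tfrac12\omega_j(N^2+1)^2>\omega_jN(2N+1)^2.
\]
The slope $k(j+1,j+2)$ is a weighted mean of $k(j+1,j^*)$ and $k(j^*,j+2)$, and it exceeds the former. It is therefore smaller than the latter, which gives the third inequality. Finally $\tau_{j^*}-\tau_{j+2}>\frac25\tau_{j+1}$, so that
\[
k(j^*,j+2)<\tfrac52\rho_{j+1}(p_{j+2}-p_{j+1})=\tfrac52\omega_{j+1}B_{j+1}<k(j+2,(j+1)^*).
\]
This proves \eqref{e:chain}. At the beginning of the sequence,
\[
1<k(0,1)=361<\rho_1(p_1-p_0)=6498<k(1,2)=\tfrac{722\cdot91^2}{82}<k(2,1^*)=722\cdot91\cdot19.
\]

Thus the slopes of consecutive chords in the $(-\tau,p)$-plane increase strictly. We apply Lemma \ref{l:interp} with $z=-\tau$, prescribing the germ $p=1/\tau$ at state $0$. At every other state the derivative $\rho^2p'(\rho)$ can be taken as close as we wish to the slope of the following chord. By the inequalities above, it then exceeds $\rho_+(p_+-p_-)$ for the shock which ends at that state. This is \eqref{e:majda}.
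\end{proof}

\subsection{Conclusion}
\begin{proof}[Proofs of Theorem \ref{t:main} and Corollary \ref{c:lip}]
Take $p$ from Lemma \ref{l:pressure}, and let $P_j$ be the point of the $j$-th inflow. These points lie alternately on the two sides of $\Sigma$, and $|P_j|$ decreases. Fix $l\ge1$. Cut $\Sigma$ along the half-line $\{\xi_2=1,\ \xi_1>1\}$, the segments $P_1P_2,\dots,P_{l-1}P_l$, and the perpendicular from $P_l$ to the opposite side. Starting from infinity, assign to the regions the states $0,1,\dots,l,l^*$, as in Figure \ref{f:train}.

Proposition \ref{p:red} gives an admissible solution with data \eqref{e:data}, whose shocks are uniformly stable by Lemma \ref{l:pressure}. All velocity jumps are normal, so $\operatorname{curl}v=0$ in distributions. The density at the origin is $\rho_{l^*}$, so different values of $l$ give different solutions.

For $t<0$ let $\psi(z)=\min\{\max\{z-1,0\},18\}$ and define
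\[
v_i=-\sgn(x_i)\,\psi\Big(\frac{|x_i|}{|t|}\Big),\qquad \log\rho=\sum_{i=1}^2\Big(\psi\Big(\frac{|x_i|}{|t|}\Big)-18\Big).
\]
Then $e^{-36}\le\rho\le1$, so $p(\rho)=\rho$ and the equations become
\[
(\partial_t+v\cdot\nabla)\log\rho+\div v=0,\qquad(\partial_t+v\cdot\nabla)v+\nabla\log\rho=0.
\]
For our ansatz they split into two one-dimensional systems. Where $1<|x_i|/|t|<19$ we have $v_i=x_i/t+\sgn x_i$, and the $i$-th summand of $\log\rho$ is $-|x_i|/t-19$. These functions solve the one-dimensional system, and elsewhere both are locally constant. The pair is Lipschitz on $\{t\le t_0\}$ for each $t_0<0$, and it converges to \eqref{e:data} as $t\uparrow0$. Gluing it to the solutions above and starting at $t=-1$ proves the corollary.
\end{proof}

\section{Second method: an open and dense set of pressures}\label{s:second}

\subsection{Reduction to two equations}
For $N>0$ and $0<\lambda<1$ let $r,N'$ be as in \eqref{e:step}, and put $R=2N+1$, $R'=2N'+1$. Given $p\in\PP$ and $\varrho>0$, define
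\[
H_1=\frac{p(\varrho R)-p(\varrho)}{R},\quad H_2=\frac{p(\varrho r)-p(\varrho)}{N+N\lambda+\lambda},\quad H_3=\frac{(1+\lambda)\,(p(\varrho rR')-p(\varrho r))}{\lambda(1-\lambda)\,rR'}.
\]

\begin{lemma}\label{l:two}
If $H_1=H_2=H_3$ for some $\varrho,\lambda,N$, then some Riemann data have two admissible polygonal solutions.
\end{lemma}

\begin{proof}
Define $s>0$ by $2\varrho s^2N=H_1$, and consider the inflow $(\varrho,s,N)$ along the $\xi_1$-axis. The three identities $H_i=2\varrho s^2N$ are the pressure conditions of Lemma \ref{l:step} for stopping, for reflecting, and for stopping after the reflection. They give two configurations, which both equal the inflow state on $\Sigma\cap\{\xi_1>s\}$.

The half-line from $P=(s,s)$ in the direction $(R,1)$ lies in $\Sigma$. Above it we replace the inflow state by the state with density $\varrho$ and velocity $P$, which is parallel to the upper side of $\Sigma$. The line carrying this half-line contains both velocities, $P$ and $(-2Ns,0)$. So the new edge is a vortex sheet, and Proposition \ref{p:red} applies to both configurations.
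\end{proof}

Let $\mathcal O$ be the set of $p\in\PP$ for which there are $\varrho>0$ and a rectangle $[\lambda_-,\lambda_+]\times[N_-,N_+]\subset\,]0,1[\,\times\,]0,\infty[$ on whose sides the following holds:
\begin{itemize}
\item[(O1)] $H_2>H_1$ for $N=N_-$, and $H_2<H_1$ for $N=N_+$;
\item[(O2)] $H_3>H_2$ for $\lambda=\lambda_+$;
\item[(O3)] $H_3<H_2$ at those points of the side $\lambda=\lambda_-$ where $H_1=H_2$.
\end{itemize}
By compactness these conditions persist under small perturbations of $p$ in $C^0_{loc}$. Hence $\mathcal O$ is open.

\begin{lemma}\label{l:power}
If $0<\gamma<\frac12$, then $p(\rho)=\rho^\gamma$ satisfies {\rm(O1)--(O3)} with $\varrho=1$.
\end{lemma}

\begin{proof}
Set $x=N(1-\lambda)$. Then
\[
r=1+\frac{N(1+\lambda^2)}{\lambda(1+x)},\qquad R'=1+\frac{(1+\lambda)x}{\lambda},
\]
and $H_3-H_2$ has the sign of $\Lambda-(1-r^{-\gamma})$, where
\[
\Lambda=\frac{(1+\lambda)(1+x)}{(1-\lambda)R'}\,\big((R')^\gamma-1\big).
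\]

Take $\lambda_+=\frac9{10}$ and write $w=x/(1+x)$. For $\lambda=\lambda_+$ we have $R'=1+\frac{19}9x$ and $r<1+21w$. Moreover $\log R'\ge2\frac{R'-1}{R'+1}\ge2w$, so $\Lambda\ge38\gamma x/R'$. This is at least $24\gamma w$ if $x\le1$, and at least $12\gamma$ if $x\ge1$. In both cases $\Lambda>\gamma\log r\ge1-r^{-\gamma}$. Thus (O2) holds for all $N$.

Next let $\lambda\to0$ along any sequence of points with $H_1=H_2$, that is,
\begin{equation}\label{e:ratio}
\frac{R^\gamma-1}{r^\gamma-1}=\frac{2N+1}{N+N\lambda+\lambda}.
\end{equation}
The right-hand side exceeds $1$. Hence $R>r$, which means $2\lambda(1+x)>1+\lambda^2$. It follows that $N\to\infty$ and $\lambda r\to1$. Now \eqref{e:ratio} gives $R/r\to2^{1/\gamma}$. So $x$ is of order $\lambda^{-1}$ and $R'$ is of order $\lambda^{-2}$. Therefore $\Lambda=O(\lambda^{1-2\gamma})\to0$, while $1-r^{-\gamma}\to1$. Thus (O3) holds for all $N$ if $\lambda_-$ is small.

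Finally, the following limits are uniform on $[\lambda_-,\lambda_+]$. As $N\to0$, we have $H_2/H_1\to(1+\lambda^2)/(2\lambda^2)>1$. As $N\to\infty$, the ratio $r$ stays bounded and $H_2/H_1\to0$. This gives (O1).
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{t:generic}]
Let $p\in\mathcal O$. For large $L$ the function
\[
H_3-H_2-L(\lambda_+-\lambda)|H_2-H_1|
\]
is negative on the side $\lambda=\lambda_-$ and positive on the side $\lambda=\lambda_+$. By (O1) and the Poincar\'e--Miranda theorem, it has a common zero with $H_2-H_1$. Lemma \ref{l:two} then gives two solutions.

If $p=\rho^\Gamma+c\rho^\gamma$, then $p(\varrho z)/(c\varrho^\gamma)\to z^\gamma$ locally uniformly as $\varrho\to0$. So $p\in\mathcal O$ by Lemma \ref{l:power}.

To prove density, fix $p\in\PP$ and $\bar\rho>0$. Condition \eqref{e:gnl} says that $\rho^2p'$ is positive with positive derivative. For large $c$ we can thus find $\tilde p\in\PP$ with $\tilde p=p$ on $]0,\bar\rho]$ and $\rho^2\tilde p'=c\rho^{4/3}$ on $[2\bar\rho,\infty[$. On the latter interval $\tilde p=3c\rho^{1/3}+\text{const}$. Since the $H_i$ involve only densities not smaller than $\varrho$, Lemma \ref{l:power} shows that $\tilde p\in\mathcal O$, with $\varrho=2\bar\rho$. Let $\bar\rho\to\infty$.
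\end{proof}

\section{Third method: a convex pressure}\label{s:third}

Let $\eps=\tan(\pi/n)$ with $n$ large, and $\Sigma=\{0<\xi_2<\eps\xi_1\}$. We use the transonic scaling of weak shock reflection (cf.\ \cite{hb}),
\[
\xi=(1+\eps^2X,\ \eps Y),\qquad v=(\eps^2a,\ \eps^3b).
\]
The lower wall is $Y=0$, and $v$ is parallel to it if $b=0$. The upper wall is $Y=1+\eps^2X$, and $v$ is parallel to it if $b=a$.

The two solutions are drawn in Figure \ref{f:mach}. They share the unbounded states $K$ and $M$, which are separated by the \emph{incident shock}. Shock number $i$ lies on a line $X+m_iY=\sigma_i$. Across it, from right to left, $(a,b)$ increases by $\delta_i(1,m_i)$. The numbered shocks are
\[
\begin{array}{lllll}
1: M\to R, & 2: R\to E', & 3: R\to S, & 4: S\to H, & 5: E'\to H,\\
6: H\to F', & 7: F'\to C', & 8: M\to E, & 9: E\to F, & 10: F\to C.
\end{array}
\]

\begin{figure}[htbp]
\centering
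\begin{tikzpicture}[xscale=1.55,yscale=1.2,font=\small,lab/.style={midway,fill=white,inner sep=1pt,font=\tiny}]
\draw (0,0)--(8,0) (0,2)--(8,2);
\draw[thick] (8,1.5)--(5.6,0);
\draw[thick] (5.6,0)--(3.5,2) node[lab]{8};
\draw[thick] (3.5,2)--(1.6,0) node[lab]{9};
\draw[thick] (1.6,0)--(.8,2) node[lab]{10};
\node at (7.4,.4) {$K$};\node at (6,1.4) {$M$};\node at (3.5,.7) {$E$};\node at (2,1.4) {$F$};\node at (.5,.7) {$C$};
\node[below] at (5.6,0) {$Q$};
\begin{scope}[yshift=-3.1cm]
\draw (0,0)--(8,0) (0,2)--(8,2);
\draw[thick] (8,1.5)--(6.4,.5)--(6.4,0);
\draw[thick,dashed] (6.4,.5)--(5,0);
\draw[thick] (6.4,.5)--(4,2) node[lab]{1};
\draw[thick] (5,0)--(3.3,1.3) node[lab]{2};
\draw[thick] (3.3,1.3)--(4,2) node[lab]{3};
\draw[thick] (3.3,1.3)--(2.5,2) node[lab]{4};
\draw[thick] (3.3,1.3)--(1.6,0) node[lab]{5};
\draw[thick] (2.5,2)--(1.6,0) node[lab]{6};
\draw[thick] (1.6,0)--(.8,2) node[lab]{7};
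\node at (7.4,.4) {$K$};\node at (6,1.4) {$M$};\node at (6.15,.18) {$D$};\node at (4.7,.9) {$R$};
\node at (3.3,.45) {$E'$};\node at (3.27,1.75) {$S$};\node at (2.6,1.25) {$H$};\node at (1.6,1.4) {$F'$};\node at (.5,.7) {$C'$};
\node[above] at (6.4,.52) {$T$};\node[below] at (5,0) {$V$};\node[below] at (1.6,0) {$A$};\node[below] at (3.3,1.25) {$J$};
\node[above] at (4,2) {$B_1$};\node[above] at (2.5,2) {$B_2$};
\end{scope}
\end{tikzpicture}
\caption{The two solutions of Theorem \ref{t:convex} (not to scale). The origin is far to the left. The dashed edge is a vortex sheet.}\label{f:mach}
\end{figure}

\subsection{Part I of the proof of Theorem \ref{t:convex}: five equations}
We fix the exact values
\begin{gather*}
y=0.975,\quad m_1=3.75,\quad m_2=3.625,\quad m_3=-1.625,\quad m_5=-1.5955,\\
m_8=3.7267525,\quad m_7=m_{10}=1.
\end{gather*}
The unknowns are $\mathbf u=(\delta_3,\delta_2,m_4,\zeta,m_9)$, where $\eps^3\zeta$ is the slope of the incident shock in the $\xi$-plane. The quantities defined below are smooth in $(\eps,\mathbf u)$ near $(0,\mathbf u_0)$, with $\mathbf u_0$ as in Part II.

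\medskip
\emph{Lines and velocities.} Lines $2,3,4,5$ pass through the point $J$ with $(X,Y)=(0,y)$. Lines $3$ and $4$ meet the upper wall at $B_1$ and $B_2$. Lines $2$ and $5$ meet the lower wall at $V$ and $A$. Line $1$ passes through $B_1$, line $6$ through $A$ and $B_2$, and line $7$ through $A$. We set
\[
b_R=-m_2\delta_2,\qquad a_R=b_R-(1-m_3)\delta_3,
\]
so that $b_{E'}=0$ and $b_S=a_S$. The two ways of computing $v_H$ agree when $\delta_4,\delta_5$ are defined by
\begin{equation}\label{e:close}
\delta_2+\delta_5=\delta_3+\delta_4,\qquad m_2\delta_2+m_5\delta_5=m_3\delta_3+m_4\delta_4.
\end{equation}
The choices
\[
\delta_1=\frac{1-m_3}{m_1-1}\,\delta_3,\qquad\delta_6=\frac{m_4-1}{1-m_6}\,\delta_4,\qquad\delta_7=-a_{F'}
\]
give $a_M=b_M=:-\mu$, $a_{F'}=b_{F'}$ and $v_{C'}=0$.

In the $\xi$-plane write $V=(V_1,0)$, so that $V_1=1+\eps^2\sigma_2$. Let $T$ be the intersection of line $1$ with the line through $v_R$ and $V$. Then $T=(T_1,\eps^5h)$ with $T_1=V_1+\eps^2Z$, where
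\[
h=\frac{m_2\delta_2Z}{V_1-\eps^2a_R},\qquad Z+\eps^4m_1h=\sigma_1-\sigma_2.
\]
The line of the incident shock passes through $T$. It meets the lower wall at the point $Q$ with
\[
X=\sigma_8:=\sigma_2+Z-h/\zeta.
\]
Line $8$ starts at $Q$. Line $9$ starts where line $8$ meets the upper wall, and line $10$ starts where line $9$ meets the lower wall. The choices
\[
\delta_8=\mu/m_8,\qquad\delta_9=-a_E/(1-m_9),\qquad\delta_{10}=-a_F
\]
give $b_E=0$, $b_F=a_F$ and $v_C=0$.

\medskip
\emph{Densities and pressures.} For all states other than $K$ we write
\[
\rho=1+\eps^2\alpha,\qquad p=\eps^2\alpha+\eps^4g.
\]
A constant will be added to the pressure at the end. Let $\alpha_M=a_M$ and let $g_M$ be a fixed constant. We define the other values by imposing \eqref{e:RH} on every numbered shock except $4$. Here $\nu=(1,\eps m)$, $\kappa=\eps^2\delta$ and $W_\pm=1+\eps^2(\sigma-a_\pm)-\eps^4mb_\pm$. Hence
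\[
\alpha_+-\alpha_-=\rho_-\delta\,\frac{1+\eps^2m^2}{W_+},\qquad g_+-g_-=\rho_-\delta\,\frac{W_-W_+-1-\eps^2m^2}{\eps^2W_+}.
\]
Both expressions are smooth at $\eps=0$. There $\alpha=a$ for every state, and $f:=g+a^2$ satisfies
\begin{equation}\label{e:f}
f_+-f_-=(2\sigma-m^2)\,\delta.
\end{equation}

\medskip
\emph{The crossing at $J$.} Let $\ell_i=\log(W_-/W_+)$ on shock $i$, and let $k$ be the chord slope in the $(-\tau,p)$-plane, as in Section \ref{s:first}. We set
\[
\Phi_1=\eps^{-4}(\ell_2+\ell_5-\ell_3-\ell_4),\qquad\Phi_2=\eps^{-2}\big(k(R,H)-k(E',S)\big).
\]
If $\Phi_1=0$, the mass condition in \eqref{e:RH} holds on shock $4$. Let $q$ be the pressure jump which \eqref{e:RH} requires there. Summing \eqref{e:bern} around $J$ gives
\[
(p_{E'}-p_R)(\tau_R+\tau_{E'})+(p_H-p_{E'})(\tau_{E'}+\tau_H)-(p_S-p_R)(\tau_R+\tau_S)-q(\tau_S+\tau_H)=0.
\]
With $p_H-p_S$ in place of $q$, the left-hand side becomes
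\[
(p_H-p_R)(\tau_{E'}-\tau_S)-(p_S-p_{E'})(\tau_R-\tau_H),
\]
which vanishes if $\Phi_2=0$. So $\Phi_1=\Phi_2=0$ implies $q=p_H-p_S$, and \eqref{e:RH} holds on shock $4$.

Expanding, we find
\begin{align*}
\ell&=\eps^2\delta+\eps^4\big(m^2\delta-\sigma\delta+\tfrac12(a_+^2-a_-^2)\big)+O(\eps^6),\\
k(i,l)&=1+\eps^2\Big(\alpha_i+\alpha_l+\frac{g_l-g_i}{\alpha_l-\alpha_i}\Big)+O(\eps^4).
\end{align*}
For $i=2,\dots,5$ we have $\sigma_i=m_iy$, and so $2\sigma_i-m_i^2=y^2-d_i^2$ with $d_i=m_i-y$. By \eqref{e:close} and \eqref{e:f}, the functions $\Phi_1,\Phi_2$ extend smoothly to $\eps=0$, where
\begin{align}
\Phi_1&=m_2^2\delta_2+m_5^2\delta_5-m_3^2\delta_3-m_4^2\delta_4\notag\\
&=(m_2-m_4)(m_2-m_5)\delta_2-(m_3-m_4)(m_3-m_5)\delta_3,\label{e:phi1}\\
\Phi_2&=\frac{d_3^2\delta_3-d_2^2\delta_2}{\delta_3-\delta_2}-\frac{d_2^2\delta_2+d_5^2\delta_5}{\delta_2+\delta_5}.\label{e:phi2}
\end{align}

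\medskip
\emph{The triple point $T$.} State $D$ has velocity $V$, and the density and pressure of $R$. Thus $TV$ is a vortex sheet. For the incident shock we take $\nu=(\eps^3\zeta,-1)$ and $\kappa=\eps^3\mu$. This gives $v_K=(u_K,0)$ with $u_K=-\eps^2\mu-\eps^6\mu\zeta$, and
\[
W_K=\eps^3\big(\zeta(T_1-u_K)-\eps^2h\big),\qquad W_M=\eps^3\big(\zeta(T_1+\eps^2\mu)-\eps^2h-\mu\big).
\]
Define
\begin{equation}\label{e:K}
\rho_K=\frac{\eps^2Z\rho_R}{T_1-u_K},\qquad p_K=p_M-\eps^3\mu\rho_KW_K.
\end{equation}
The first formula is the mass condition on the vertical shock $K\to D$. The second is the pressure condition on the incident shock. The two remaining conditions on these shocks are the vanishing of
\[
\Phi_3=\eps^{-2}(p_R-p_K)-(V_1-u_K)\rho_RZ,\qquad\Phi_4=\eps^{-3}(\rho_MW_M-\rho_KW_K).
\]
They extend smoothly to $\eps=0$, where
\begin{equation}\label{e:phi34}
\Phi_3=\delta_1-(\sigma_1-\sigma_2),\qquad\Phi_4=\zeta-\mu.
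\end{equation}

\medskip
\emph{The states at rest.} At $\eps=0$ we have $\alpha_C=\alpha_{C'}=0$. One more equation is thus needed to put $C$ and $C'$ on the same convex graph. For a smooth function $G$, to be chosen in Part III, set
\[
\Phi_5=\big(g_C-G(\alpha_C)\big)-\big(g_{C'}-G(\alpha_{C'})\big).
\]
At $\eps=0$ this does not depend on $G$. Since $\sigma_9=\sigma_{10}=\sigma_8-m_8+m_9$ and $\delta_{10}=-m_9\delta_9$, formula \eqref{e:f} gives
\begin{equation}\label{e:phi5}
\Phi_5=f_E-a_E(2\sigma_8-2m_8+3m_9)-f_{C'}.
\end{equation}

\subsection{Part II of the proof of Theorem \ref{t:convex}: the limit system}

\begin{lemma}\label{l:limit}
At $\eps=0$ the map $\Phi=(\Phi_1,\dots,\Phi_5)$ has a zero $\mathbf u_0$ at which $D_{\mathbf u}\Phi$ is invertible and all $\delta_i$ are positive. The points $(a,g)$ of the states $M,R,E,E',S,H,F,F',C$ have strictly increasing abscissae, and the slopes of consecutive chords increase strictly.
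\end{lemma}

\begin{proof}
We solve the equations one at a time. Since $\sigma_1=m_1+m_3(y-1)=3.790625$ and $\sigma_2=3.534375$, the equation $\Phi_3=0$ gives
\[
\delta_1=Z=\tfrac{41}{160},\qquad\delta_3=\tfrac{22}{21}\,\delta_1.
\]
By \eqref{e:phi1}, the equation $\Phi_1=0$ determines $\delta_2$ as a function of $m_4$. Together with \eqref{e:close}, it says that
\[
\delta_2\pi(d_2)+\delta_5\pi(d_5)=\delta_3\pi(d_3)+\delta_4\pi(d_4)
\]
for every polynomial $\pi$ of degree at most two. The left-hand side therefore vanishes for $\pi=(z-d_2)(z-d_5)$ and for $\pi=(z-d_3)(z-d_4)$. A linear combination of these two polynomials has the form $z^2-\theta$, and $\theta$ must then be the second fraction in \eqref{e:phi2}. With $\beta=d_2-d_4$ and $\beta'=d_5-d_3$, one finds
\[
\theta=\frac{\beta d_3d_5+\beta'd_2d_4}{\beta+\beta'}.
\]
The same argument with the indices $3$ and $5$ exchanged shows that the first fraction is given by this formula with $-\beta'$ in place of $\beta'$. Hence, on $\{\Phi_1=0\}$,
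\[
\Phi_2=\frac{2\beta\beta'}{\beta^2-\beta'^2}\,(d_3d_5-d_2d_4).
\]
Here $d_2=2.65$, $d_3=-2.6$ and $d_5=-2.5705$. So $\Phi_2$ has a simple zero at $d_4=2.522$, where $\beta=0.128$ and $\beta'=0.0295$. We obtain
\begin{gather*}
m_4=3.497,\qquad\delta_2=\tfrac{767}{3392}\,\delta_3,\qquad\delta_4=\tfrac{1325}{1261}\,\delta_2,\qquad\delta_5=\tfrac{5200}{5141}\,\delta_3,\\
\sigma_5=\sigma_6=\sigma_7=-1.5556125,\qquad m_6=-1.4681875.
\end{gather*}
Next, $\Phi_4=0$ gives $\zeta=\mu$, so that $\sigma_8=\sigma_1-m_2\delta_2Z/\mu\approx3.742879264164$. Finally \eqref{e:phi5} is affine in $m_9$ with slope $-3a_E\neq0$, and it vanishes at $m_9\approx-1.5718664175$. Each equation had nonzero derivative in the unknown it determined, and did not involve the later unknowns except for the elimination of $\delta_2$. Hence $D_{\mathbf u}\Phi$ is invertible.

All these numbers are rational. We choose the constant $g_M$ so that $f_{C'}=0$. Formula \eqref{e:f} gives the following values, rounded to the digits shown. The last column is the slope $\frac{\tilde f-f}{\tilde a-a}-(a+\tilde a)$ of the chord of $g$ from a state to the next one.
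\[
\begin{array}{c|r|r|r}
\text{state}&a\qquad\ &f\qquad\ &\text{slope}\\ \hline
M&-1.180984165&6.075881089&-4.376\\
R&-0.924734165&4.415060776&-4.283\\
E&-0.864090525&4.046834667&-4.250\\
E'&-0.864031637&4.046482612&-4.212\\
S&-0.656281784&2.855520226&-4.161\\
H&-0.592498398&2.510461099&-4.147\\
F&-0.528112529&2.171323735&-4.000\\
F'&-0.527970434&2.170605246&-3.583\\
C,\ C'&0&0&
\end{array}
\]
Consecutive abscissae differ by more than $5\cdot10^{-5}$. So the rounding of $a$ and $f$ affects each slope by less than $10^{-3}$, whereas consecutive slopes differ by more than $10^{-2}$. The order of the abscissae also shows that all $\delta_i$ are positive.
\end{proof}

\subsection{Part III of the proof of Theorem \ref{t:convex}: the pressure}
By Lemmas \ref{l:limit} and \ref{l:interp} there is a smooth $G$ on $[-2,1]$ with $G''>0$ whose graph contains the nine limit points $(a,g)$. We use it in $\Phi_5$. For small $\eps$ the implicit function theorem gives a solution $\mathbf u_\eps$ of $\Phi=0$, with $\mathbf u_\eps\to\mathbf u_0$.

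The errors $g-G(\alpha)$ of the states in the table tend to $0$ with $\eps$. Those of $C$ and $C'$ are equal, because $\Phi_5=0$. Fix nine cut-off functions with disjoint supports, each equal to $1$ near one of the limit abscissae. Multiply them by the corresponding errors and add them to $G$. For small $\eps$ the result is a strictly convex function whose graph contains all the points $(\alpha,g)$. Hence the distinct points $(\rho,p)$ of the states other than $K$ lie on a graph, with strictly increasing chord slopes of size $1+O(\eps^2)$.

By \eqref{e:K}, $\rho_K$ is positive and of order $\eps^2$, and $p_M-p_K$ is positive and of order $\eps^8$. So the chord from $K$ to $M$ has a positive slope, smaller than all the others. Apply Lemma \ref{l:interp} with $z=\rho$ and a positive derivative at $\rho_K$. Extend the result to $[0,\infty[$ with $p'>0$ and $p''>0$, and add a constant to make it positive. This law belongs to $\PP$ and produces all the pressure jumps used in Part I.

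It remains to check that the edges are placed as in Figure \ref{f:mach}. At $\eps=0$ the point $J$ is interior to the strip. The $X$-coordinates of $A,V,Q,T$ are approximately $-1.56,\ 3.53,\ 3.74,\ 3.79$, and $T$ lies above the lower wall for $\eps>0$ since $h>0$. Lines $7,4,3$ meet the upper wall at $X\approx-2.56,\ -0.09,\ 0.04$. Line $1$ stays to the right of line $2$, at distance $0.25625-0.125\,Y$. Lines $8,9,10$ end at $X\approx0.02,\ -1.56,\ -2.56$. These orderings persist for small $\eps$. The incident shock has slope $\eps^3\zeta\in\,]0,\eps[$, so it reaches infinity inside $\Sigma$.

Thus, for large $n$, both patterns satisfy the hypotheses of Proposition \ref{p:red}. They agree outside a bounded set, so they have the same Riemann data. They are different, since only the second contains a vortex sheet. Finally, \eqref{e:majda} holds at every shock because $p$ is convex. This proves Theorem \ref{t:convex}.\qed

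\begin{thebibliography}{99}

\bibitem{bd} G.~Ben-Dor, \emph{Shock Wave Reflection Phenomena}, 2nd ed., Springer, 2007.

\bibitem{bs} S.~Benzoni-Gavage and D.~Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations: First-Order Systems and Applications}, Oxford University Press, 2007.

\bibitem{bm} D.~W.~Boutros and S.~Markfelder, Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data, arXiv:2606.14308.

\bibitem{cf} G.-Q.~Chen and M.~Feldman, \emph{The Mathematics of Shock Reflection-Diffraction and von Neumann's Conjectures}, Princeton University Press, 2018.

\bibitem{cfx} G.-Q.~Chen, M.~Feldman and W.~Xiang, Uniqueness and stability for the shock reflection-diffraction problem for potential flow, arXiv:1904.00114.

\bibitem{cdk} E.~Chiodaroli, C.~De~Lellis and O.~Kreml, Global ill-posedness of the isentropic system of gas dynamics, \emph{Comm. Pure Appl. Math.} 68 (2015), 1157--1190.

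\bibitem{ck} E.~Chiodaroli and O.~Kreml, Non-uniqueness of admissible weak solutions to the Riemann problem for isentropic Euler equations, \emph{Nonlinearity} 31 (2018), 1441--1460.

\bibitem{ckms} E.~Chiodaroli, O.~Kreml, V.~M\'acha and S.~Schwarzacher, Non-uniqueness of admissible weak solutions to the compressible Euler equations with smooth initial data, \emph{Trans. Amer. Math. Soc.} 374 (2021), 2269--2295.

\bibitem{da} C.~M.~Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{dls} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr., On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.

\bibitem{el} V.~Elling, A possible counterexample to well posedness of entropy solutions and to Godunov scheme convergence, \emph{Math. Comp.} 75 (2006), 1721--1733.

\bibitem{el2} V.~Elling, Non-existence of strong regular reflections in self-similar potential flow, arXiv:1104.0330.

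\bibitem{ell} V.~Elling and T.-P.~Liu, Supersonic flow onto a solid wedge, \emph{Comm. Pure Appl. Math.} 61 (2008), 1347--1448.

\bibitem{gk} V.~Giri and H.~Kwon, On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations, \emph{Arch. Ration. Mech. Anal.} 245 (2022), 1213--1283.

\bibitem{ho} K.~Horimoto, Non-uniqueness of admissible weak solutions to the two-dimensional barotropic compressible Euler system with contact discontinuities, arXiv:2603.23921.

\bibitem{hb} J.~K.~Hunter and M.~Brio, Weak shock reflection, \emph{J. Fluid Mech.} 410 (2000), 235--261.

\bibitem{km} C.~Klingenberg and S.~Markfelder, The Riemann problem for the multidimensional isentropic system of gas dynamics is ill-posed if it contains a shock, \emph{Arch. Ration. Mech. Anal.} 227 (2018), 967--994.

\bibitem{kr} S.~G.~Krupa, The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture, arXiv:2609.09353.

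\bibitem{ks} S.~G.~Krupa and L.~Sz\'ekelyhidi, Jr., Contact discontinuities for 2-D isentropic Euler are unique in 1-D but wildly non-unique otherwise, arXiv:2409.11296.

\bibitem{ma} A.~Majda, The stability of multidimensional shock fronts, \emph{Mem. Amer. Math. Soc.} 41 (1983), no.~275.

\bibitem{se} D.~Serre, Shock reflection in gas dynamics, in \emph{Handbook of Mathematical Fluid Dynamics}, Vol.~IV, Elsevier, 2007.

\bibitem{sev} M.~Sever, Uniqueness failure for entropy solutions of hyperbolic systems of conservation laws, \emph{Comm. Pure Appl. Math.} 42 (1989), 173--183.

\bibitem{vg} A.~L.~Velikovich and J.~L.~Giuliani, Solution of the Noh problem with an arbitrary equation of state, \emph{Phys. Rev. E} 98 (2018), 013105.

\bibitem{zz} T.~Zhang and Y.~Zheng, Conjecture on the structure of solutions of the Riemann problem for two-dimensional gas dynamics systems, \emph{SIAM J. Math. Anal.} 21 (1990), 593--630.

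\end{thebibliography}

\end{document}
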